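\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\numberwithin{equation}{section}
\makeatletter\let\c@equation\c@subsection\makeatother

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\Fl}{\mathcal F}
\newcommand{\Ni}{\mathcal N}
\newcommand{\HH}{\mathcal H}
\newcommand{\DB}{\underline\Omega}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fh}{\mathfrak h}
\newcommand{\KMW}{\mathbf K^{MW}}
\DeclareMathOperator{\Sym}{Sym}
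\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\DR}{DR}

\title[Vector Bundles on Nilpotent Orbit Closures]{Vector Bundles on Nilpotent Orbit Closures and Affine Schubert Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be the closure of a nilpotent conjugacy class of complex matrices, or the nilpotent cone of a complex semisimple Lie algebra.
We prove that every algebraic vector bundle on $X$ is trivial.
We further prove this for the opposite cell of any Schubert variety in an affine flag variety of type $A$.
The main step is a vanishing theorem for the Du Bois complexes of affine Schubert varieties.
It comes from identifying, on a Bott--Samelson variety, the equations for conormal vectors with the equations for the zeros of vector fields.
The method also applies to the conormal varieties of determinantal varieties.
\end{abstract}

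\maketitle

\section{Introduction}

Given a cyclic quiver and a dimension vector, the nilpotent representations form finitely many orbits.
For the quiver with one vertex, these are the nilpotent conjugacy classes of matrices.
For two vertices, the orbit closures include the conormal varieties of determinantal varieties, studied by Strickland \cite{Str}.
Lusztig \cite{Lus81,Lus90} has embedded all these orbit closures as open subsets in affine Schubert varieties of type $A$.
Lakshmibai and Singh \cite{LSi} have found such embeddings for a class of conormal varieties in every cominuscule type.
The purpose of these embeddings is to bring the theory of Schubert varieties to bear on the coordinate rings, for example to show that they are normal and Cohen--Macaulay.

We use this approach to solve \emph{Serre's problem} for these rings: are all finitely generated projective modules free?
For polynomial rings, the answer is yes, by Quillen and Suslin.
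Gubeladze \cite{Gub} has extended this to normal affine toric varieties.
For general graded rings, see \cite{Lam,Ban} for results in dimension two and in large rank.
Good singularities alone do not suffice.
The cone over a smooth cubic surface $S$ is a hypersurface with rational singularities, but its Grothendieck group is larger than $\Z$, because $H^1(S,\Omega^1_S(1))\neq0$ (see \cite{CHWW2}).

We work over $\C$. Our main result is the following:

\begin{theorem}\label{introMain}
Every algebraic vector bundle on each of the following varieties is trivial.
\begin{enumerate}
\item The closure of a nilpotent conjugacy class in $\mathfrak{gl}_n$, and more generally the orbit closure of a nilpotent representation of an oriented cyclic quiver.
\item The nilpotent cone of a semisimple Lie algebra.
\item The opposite cell, and more generally any Kazhdan--Lusztig slice, of a Schubert variety in a partial flag variety of affine type $A$ or of finite type.
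\item The conormal variety of a usual, symmetric, or skew-symmetric determinantal variety.
\end{enumerate}
\end{theorem}

Corti\~nas, Haesemeyer, Walker, and Weibel \cite{CHWW1} have expressed the failure of homotopy invariance of $K_0(X)$ in terms of the Du Bois complexes $\DB^p_X$.
Our second result gives the vanishing that their formula calls for.

\begin{theorem}\label{introDB}
Let $G$ be a simply connected, almost simple group, and $X$ a Schubert variety in a partial flag variety of the loop group $LG$.
\begin{enumerate}
\item We have $\HH^q(\DB^p_X)=0$ for $q>p$.
\item If $G=SL_n$, then also $\HH^p(\DB^p_X)=0$ for $p\geq1$.
\item For any $G$ and $p\geq1$, the sheaf $\HH^p(\DB^p_X)$ vanishes at each point where some Schubert variety containing $X$ is smooth.
\end{enumerate}
\end{theorem}

Part (2) lies deeper than part (3), since an affine flag variety is not a union of smooth varieties (cf. \cite{FGT}).
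We do not know whether (2) holds for every $G$.
If it does, our proof gives Theorem \ref{introMain}(3) in all untwisted affine types.

Vanishing in the range $q>p$ goes back to Broer \cite{Bro} for flag varieties, Brion \cite{Bri} for log homogeneous varieties, and Kaledin \cite{Kal} for symplectic resolutions.
Like Broer and Brion, we use the Koszul complex of a family of vector fields.
We control it by Saito's strictness theorem, an idea used by Ginzburg \cite{Gin} for commuting varieties.
The correspondences in Section 3 are those of Bezrukavnikov and Riche \cite{BR}, who have also related them to Hodge modules.

Theorem \ref{introDB} leads to stable triviality.
To pass to triviality, we need the case of complex cones in a question of Suslin on unimodular rows (see \cite{Rao}), and we include a proof of that case.
It follows the divisibility strategy of Fasel, Rao, and Swan \cite{FRS}, and relies on the motivic homotopy theory of \cite{Mor,AFH,ABH}.

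The paper is organized in the following way.
In Section 2, we collect what we need on Schubert varieties, Du Bois complexes, and $K_0$.
In Section 3, we compare two Koszul complexes on a Bott--Samelson variety, and prove parts (1) and (3) of Theorem \ref{introDB}.
In Section 4, we treat the nilpotent cone, and deduce part (2).
In Section 5, we show that stably trivial bundles on a cone are trivial.
In Section 6, we prove Theorem \ref{introMain}.

\section{Schubert Varieties and Du Bois Complexes}

In this section, we fix notation and derive two consequences of known results, Lemmas \ref{koszul} and \ref{k0}.
Our references are \cite{Kum} for Schubert varieties, and \cite{Sai90,Sai00} for Hodge modules.
Varieties are reduced, but may be reducible.
A \emph{cone} is the spectrum of a finitely generated graded algebra $R=\bigoplus_{i\geq0}R_i$ with $R_0=\C$.

\subsection{The Loop Group}
Let $G$ be simply connected and almost simple, with Lie algebra $\fg$.
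Let $LG=G(\C((t)))$, let $\mathcal B$ be the standard Iwahori subgroup, and let $\Fl=LG/\mathcal B$, with base point $e$.
The constant term of the Killing form is a non-degenerate $LG$-invariant form on $\fg((t))$.
For $x\in\Fl$, let $\fb_x$ be the Lie algebra of the stabilizer of $x$.
Its pro-nilpotent radical is $\fn_x=\fb_x^\perp$, and the tangent space of $\Fl$ at $x$ is $\fg((t))/\fb_x$.

\subsection{Schubert Varieties}\label{schubert}
Let $\mathcal P\supset\mathcal B$ be a parahoric subgroup.
The Schubert variety $X(w)\subset LG/\mathcal P$ is the closure of the affine cell $\mathcal Bw\mathcal P/\mathcal P$.
It is normal and projective.
The flag varieties of $G$, and their Schubert subvarieties, are special cases.

For $v\leq w$, the \emph{Kazhdan--Lusztig slice} is $X(w)\cap\mathcal B^-v\mathcal P/\mathcal P$, where $\mathcal B^-\subset G(\C[t^{-1}])$ is opposite to $\mathcal B$.
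For $v=1$, this is the \emph{opposite cell}.
The product of the slice with an affine space is open in $X(w)$, see \cite{KL}.
A suitable one-parameter subgroup of the torus, extended by loop rotation, contracts the slice to $v$. Hence the slice is a cone.

\subsection{Coordinates}\label{coords}
Let $\mathcal U^-\subset\mathcal B^-$ consist of the loops whose value at $t=\infty$ is unipotent.
The maps $g\mapsto vge$ identify $\mathcal U^-$ with open subsets that cover $\Fl$.
Fix a faithful representation of $G$.
Finitely many coefficients $y_1,\ldots,y_N$ of the matrix entries of $g$ then embed $X(w)\cap v\,\mathcal U^-e$ as a closed subvariety of $\A^N$.

Write a tangent vector at $g$ as $g\eta$, with $\eta\in\operatorname{Lie}\mathcal U^-$.
Then $dy_j(g\eta)$ involves finitely many coefficients of $\eta$, and depends regularly on $g$.
It is therefore the pairing of $\eta$ with an element of $\fn_e$.
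Transporting this element by $Ad(vg)$, we see that \emph{$dy_j$ is given by pairing with a regular section of the family $(\fn_x)_x$}.

\subsection{Du Bois Complexes}\label{dubois}
We write $\Q_X$ for the constant object of the derived category of mixed Hodge modules on $X$.
The exact functor $\gr^p_F\DR$ takes this category to $D^b_{\mathrm{coh}}(X)$, and commutes with proper direct images.
It takes a single mixed Hodge module to a complex in degrees $\leq0$.
We have $\DB^p_X=\gr_F^p\DR(\Q_X)[p]$, see \cite{Sai00}.

For $Z\subset X$ closed with open complement $j$, set $\DB^p_{X,Z}=\gr_F^p\DR(j_!\Q)[p]$.
There is an exact triangle
\begin{align}\label{triangle}
\DB^p_{X,Z}\longrightarrow\DB^p_X\longrightarrow\DB^p_Z.
\end{align}
Suppose $\pi:Y\to X$ is proper and an isomorphism over $X\setminus Z$, with $Y$ smooth and $D=\pi^{-1}(Z)$ a simple normal crossing divisor. Then
\begin{align}\label{logres}
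\DB^p_{X,Z}=R\pi_*\,\Omega^p_Y(\log D)(-D).
\end{align}

\begin{defn}\label{propV}
We say that $X$ has \emph{property (V)} if $\HH^q(\DB^p_X)=0$ for all $p$ and all $q\geq\max(p,1)$.
\end{defn}

Du Bois complexes commute with \'etale pull-back, and
\[
\DB^p_{X\times\A^1}=(\DB^p_X\boxtimes\OO_{\A^1})\oplus(\DB^{p-1}_X\boxtimes\Omega^1_{\A^1}).
\]
Hence, for a smooth morphism $X'\to X$, property (V) holds at a point of $X'$ if and only if it holds at the image of that point.
The same is true of vanishing in the range $q>p$.

\subsection{Koszul Complexes of Forms}
Let $Y$ be smooth of dimension $l$, and $D\subset Y$ a simple normal crossing divisor.
For $\omega_1,\ldots,\omega_r\in H^0(Y,\Omega^1_Y(\log D))$, set
\[
K(\omega)=R\Gamma\Big(Y,\ \big(\Omega^\bullet_Y(\log D)(-D)\otimes\C[\zeta_1,\ldots,\zeta_r],\ \textstyle\sum_i\zeta_i\,\omega_i\wedge\big)\Big)[l].
\]

\begin{lemma}\label{koszul}
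Let $U$ be closed in an affine open subset of $\A^N$, with coordinates $y_1,\ldots,y_N$.
Let $\pi:Y\to U$ be a projective morphism which maps $Y\setminus D$ isomorphically onto an affine open subset of $U$.
Suppose every $\pi^*dy_j$ lies in the $\OO(U)$-span of $\omega_1,\ldots,\omega_r$.
Then $K(\omega)$ has no cohomology in positive degrees.
\end{lemma}
\begin{proof}
Consider first the forms $dy=(\pi^*dy_j)_j$.
Let $j:Y\setminus D\to Y$ be the inclusion.
The filtered de Rham complex of $j_!\Q[l]$ is $\Omega^\bullet_Y(\log D)(-D)[l]$, see \cite[3.11]{Sai90}.
Hence $K(dy)$ is the associated graded complex of the filtered $\mathcal D$-module direct image of $j_!\Q[l]$ in the given open subset of $\A^N$.
This direct image is strict, by \cite[2.14]{Sai90}.
It is concentrated in degree $0$, since extension by zero along an affine immersion preserves perversity.
Thus $K(dy)$ is concentrated in degree $0$.

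Next, we have $K(dy,\omega)\otimes^L_{\C[\zeta]}\C=K(dy)$, where $\zeta$ denotes the variables attached to $\omega$.
The complex $K(dy,\omega)$ is bounded. It is graded by polynomial degree minus form degree, and this grading is bounded below.
Nakayama's lemma, applied to its top cohomology, shows that it has no cohomology in positive degrees.
Finally, by hypothesis, an $\OO(U)$-linear change of variables identifies $K(dy,\omega)$ with the tensor product of $K(\omega)$ and a polynomial ring in $N$ variables.
\end{proof}

\begin{lemma}\label{k0}
Let $X$ be a normal cone with property (V). Then every vector bundle on $X$ is stably trivial.
\end{lemma}
\begin{proof}
Let $R=\OO(X)$, and let $NK_0(R)$ be the cokernel of $K_0(R)\to K_0(R[t])$.
By \cite[Theorem 0.1]{CHWW1}, this group is the tensor product of $t\Q[t]$ with
\[
R^+/R\ \oplus\ \bigoplus_{p\geq1}H^p_{\mathrm{cdh}}(X,\Omega^p_{/\Q}),
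\]
where $R^+$ is the seminormalization. Here $R^+=R$.
The cdh sheaf $\Omega^p_{/\Q}$ has a finite filtration with quotients $\Omega^a_{\C/\Q}\otimes_\C\Omega^{p-a}_{/\C}$, for $0\leq a\leq p$.
By \cite{HJ}, we have $H^p_{\mathrm{cdh}}(X,\Omega^{p-a}_{/\C})=\mathbb H^p(X,\DB^{p-a}_X)$.
This vanishes for $p\geq1$, since $X$ is affine and has property (V).

Thus $K_0(R[t])=K_0(R)$, so evaluation at $t=0$ and at $t=1$ agree on $K_0(R[t])$.
Composing with the homomorphism $R\to R[t]$, $\sum r_i\mapsto\sum r_it^i$, we see that the identity of $K_0(R)$ factors through $K_0(\C)=\Z$.
\end{proof}

\section{The Bott--Samelson Variety}

Fix a Schubert variety $X=X(w)$ in $\Fl$, and let $\partial X$ be the complement of its open cell.
Our goal in this section is Theorem \ref{cells}.
At a point $x$ of the open cell, the stabilizer of $x$ in $\fb_e$ is $\fb_e\cap\fb_x$, while the conormal space of the cell is $\fn_e\cap\fn_x$.
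We show that this near coincidence extends across the boundary of a Bott--Samelson resolution, as an equality of derived intersections.

\subsection{The Resolution}
Let $w=s_1\ldots s_l$ be a reduced expression.
Let $Y$ be the variety of sequences $e=x_0,x_1,\ldots,x_l$ in $\Fl$ such that $x_{i-1}$ and $x_i$ lie on a line $\ell_i\cong\PP^1$ of type $s_i$.
It is smooth and projective of dimension $l$.
The divisors $D_i=\{x_{i-1}=x_i\}$ form a simple normal crossing divisor $D$.
The map $\pi:Y\to X$ given by $x_l$ satisfies $\pi^{-1}(\partial X)=D$, and is an isomorphism over $X\setminus\partial X$.
By \cite[Proposition 8.1.2]{Kum}, there is a line bundle $L$ on $X$ such that
\begin{align}\label{canonical}
\omega_Y\cong\OO_Y(-D)\otimes\pi^*L.
\end{align}

\subsection{Tautological Bundles}
Write $\fb_i=\fb_{x_i}$ and $\fn_i=\fn_{x_i}$. Let $\fp_i\supset\fb_{i-1}+\fb_i$ be the Lie algebra of the stabilizer of $\ell_i$.
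For $m$ large, all these spaces, and the $\fp_i^\perp$, lie between $t^m\fg[[t]]$ and its orthogonal $t^{1-m}\fg[[t]]$.
We divide by $t^m\fg[[t]]$, and view them as sub-bundles of the trivial bundle on $Y$ with fibre
\[
V=t^{1-m}\fg[[t]]/t^m\fg[[t]].
\]
The form on $V$ is non-degenerate.
The bundle $\fb_0$ is trivial, and $\fb_l$ is pulled back from $X$.
With $\eta_0=0$, the tangent bundle of $Y$ is
\begin{align}\label{tangent}
T_Y=\big\{(\eta_1,\ldots,\eta_l)\ \big|\ \eta_i\in V/\fb_i,\ \eta_i-\eta_{i-1}\in\fp_i\big\},
\end{align}
and $d\pi(\eta)=\eta_l$.
The conditions $\eta_1=\cdots=\eta_{i-1}=0$ filter $T_Y$, with line bundle quotients $\fp_i/\fb_i$.

\begin{lemma}\label{rank1}
There is a sub-bundle $R_i\supset\fp_i^\perp$, of corank one in both $\fb_{i-1}$ and $\fb_i$, such that each of the natural maps of line bundles
\[
\fb_{i-1}/R_i\longrightarrow\fp_i/\fb_i,\qquad\qquad R_i^\perp/\fn_i\longrightarrow\fp_i/\fb_i
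\]
has divisor of zeros $D_i$.
\end{lemma}
\begin{proof}
The algebra $\fp_i$ maps onto the vector fields on $\ell_i$, and $\fp_i^\perp$ acts trivially.
Let $R_i$ consist of the elements whose vector field vanishes on the degree two divisor $x_{i-1}+x_i$.
Locally on $Y$, choose a coordinate $u$ on $\ell_i$ in which $x_{i-1}=a$ and $x_i=b$ are finite.
Then $a-b$ is an equation for $D_i$, and $R_i$ is the preimage of the line spanned by $(u-a)(u-b)\partial_u$.

The quotient $\fb_{i-1}/R_i$ is generated by $(u-a)\partial_u$. Its value at $b$ is $(b-a)\partial_u$, which proves the claim for the first map.
The transpose of the second map is $\fn_i/\fp_i^\perp\to\fb_i/R_i$.
Its source is generated by $(u-b)^2\partial_u$, and its target by $(u-b)\partial_u$.
The claim now follows from
\[
(u-b)^2=(u-a)(u-b)+(a-b)(u-b).\qedhere
\]
\end{proof}

\subsection{The Bundle $\mathcal A$}
Embed $R_i$ in $\fb_{i-1}\oplus\fb_i$ by $\xi\mapsto(\xi,-\xi)$, and set
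\[
\mathcal A=\bigoplus_{i=0}^l\fb_i\Big/\bigoplus_{i=1}^lR_i.
\]
The map from $\bigoplus R_i$ remains injective on fibres when either $\fb_0$ or $\fb_l$ is omitted from the target, since it is then triangular.
Hence $\mathcal A$ is a vector bundle containing both $\fb_0$ and $\fb_l$ as sub-bundles of corank $l$.

We shall use the following remark twice.
Let $E\to T_Y$ be a map of bundles of rank $l$, whose image is tangent to each $D_i$, and whose determinant has divisor $D$.
Then $E\to T_Y(-\log D)$ is an isomorphism, because the determinant of $T_Y(-\log D)\to T_Y$ also has divisor $D$.

\begin{prop}\label{fields}
We have $\mathcal A/\fb_l\cong T_Y(-\log D)$.
\end{prop}
\begin{proof}
Send $\xi\in\fb_i$ to the tangent vector with $\eta_j=0$ for $j\leq i$, and $\eta_j=\xi$ for $j>i$.
This vector is tangent to every $D_j$.
It is zero for $i=l$, and the two vectors attached to an element of $R_i$ agree.
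We thus get a map $\mathcal A/\fb_l\to T_Y$.
Filter the source by the images of $\bigoplus_{j\geq i-1}\fb_j$.
The map respects the filtrations, and on quotients it is $\fb_{i-1}/R_i\to\fp_i/\fb_i$.
By Lemma \ref{rank1}, its determinant has divisor $D$.
\end{proof}

\begin{prop}\label{forms}
We have $\mathcal A/\fb_0\cong\Omega^1_Y(\log D)$.
Under this isomorphism, the map $\fn_l\subset\fb_l\to\mathcal A/\fb_0$ is the transpose of $d\pi$.
\end{prop}
\begin{proof}
The form on $V$ identifies $\fb_i^*$ with $V/\fn_i$. Hence, with $\eta_0=0$,
\[
(\mathcal A/\fb_0)^*=\big\{(\eta_1,\ldots,\eta_l)\ \big|\ \eta_i\in V/\fn_i,\ \eta_i-\eta_{i-1}\in R_i^\perp\big\}.
\]
Since $R_i^\perp\subset\fp_i$, reduction of each $\eta_i$ modulo $\fb_i$ maps this bundle to $T_Y$, see \eqref{tangent}.
Along $D_i$ we have $R_i^\perp\subset\fb_i$, by Lemma \ref{rank1}, so the image is tangent to $D_i$.
The map is triangular, with diagonal entries $R_i^\perp/\fn_i\to\fp_i/\fb_i$.
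Its determinant therefore has divisor $D$, and so $(\mathcal A/\fb_0)^*\cong T_Y(-\log D)$.
The transpose of $\fn_l\to\mathcal A/\fb_0$ sends $\eta$ to $\eta_l$ modulo $\fb_l$, which is $d\pi(\eta)$.
\end{proof}

\begin{theorem}\label{cells}
We have $\HH^q(\DB^p_{X,\partial X})=0$ for $q>p$.
\end{theorem}
\begin{proof}
The statement is local on $X$.
Let $U\subset X$ be an affine open subset, principal in one of the charts of Section \ref{coords}, over which $L$ and $\fb_l$ are trivial.
We replace $Y$ by $\pi^{-1}(U)$.

On the total space of $\mathcal A$, the sub-bundle $\fb_0$ is the zero scheme of a regular section of the pull-back of $\mathcal A/\fb_0$. Likewise, $\fb_l$ is cut out by a regular section of $\mathcal A/\fb_l$.
We may compute $\OO_{\fb_0}\otimes^L_{\OO_{\mathcal A}}\OO_{\fb_l}$ from the Koszul resolution of either factor.
By Propositions \ref{fields} and \ref{forms}, this gives an isomorphism
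\begin{align}\label{twoKoszul}
\textstyle\bigwedge^\bullet T_Y(-\log D)\otimes\Sym\fb_l^*\ \cong\ \bigwedge^\bullet\Omega^1_Y(\log D)\otimes\Sym\fb_0^*
\end{align}
in the derived category of $\OO_Y$-modules. On each side, $\bigwedge^i$ is in degree $-i$.

Tensor \eqref{twoKoszul} with $\omega_Y\cong\OO_Y(-D)$, see \eqref{canonical}, and apply $R\Gamma(Y,-)$.
We have
\[
\textstyle\bigwedge^iT_Y(-\log D)\otimes\omega_Y=\Omega_Y^{l-i}(\log D)(-D).
\]
So the left side becomes $K(\omega)$, where the forms $\omega$ are the images of a basis of $\fb_l$.
By Section \ref{coords} and Proposition \ref{forms}, their $\OO(U)$-span contains every $\pi^*dy_j$.
The intersection of $U$ with the open cell is affine.
Hence Lemma \ref{koszul} applies, and the left side has no cohomology in positive degrees.

The same is then true of the right side.
Since $\fb_0$ is a trivial bundle, the right side is a complex of modules over the polynomial ring $\Sym\fb_0^*$.
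Its derived tensor product with the residue field at the origin again has no cohomology in positive degrees.
The Koszul differential vanishes at the origin, so this tensor product is
\[
\bigoplus_pR\Gamma\big(Y,\Omega^p_Y(\log D)(-D)\big)[p].
\]
Thus $H^q(Y,\Omega^p_Y(\log D)(-D))=0$ for $q>p$, and we conclude by \eqref{logres}.
\end{proof}

\begin{cor}\label{onto}
Let $Z\subset Z'$ be finite unions of Schubert varieties in $\Fl$.
Then $\HH^q(\DB^p_{Z'})=0$ for $q>p$, and the map $\HH^p(\DB^p_{Z'})\to\HH^p(\DB^p_Z)$ is surjective.
In particular, $Z$ has property (V) at each of its points where $Z'$ does.
\end{cor}
\begin{proof}
We obtain $Z'$ from $Z$ by adding one cell at a time.
Hence $\DB^p_{Z',Z}$ is an iterated extension of complexes as in Theorem \ref{cells}, and has no cohomology in degrees $>p$.
Taking $Z$ empty gives the first claim. The second follows from \eqref{triangle}.
\end{proof}

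The projection $\Fl\to LG/\mathcal P$ is a smooth fibre bundle, and the preimage of a Schubert variety is a Schubert variety.
So Corollary \ref{onto} proves parts (1) and (3) of Theorem \ref{introDB}.

\section{The Nilpotent Cone}

In this section, we show that the nilpotent cone $\Ni$ of a semisimple Lie algebra $\fg$ has property (V).
We then use nilpotent cones in place of a smooth ambient Schubert variety to finish the proof of Theorem \ref{introDB}.

\subsection{The Springer Resolution}
Let $\mu:\widetilde\fg\to\fg$ be the Grothendieck--Springer map.
It is proper, surjective, and generically finite.
There is a smooth map from $\widetilde\fg$ to the Cartan algebra $\fh$, whose fibre over $0$ is $\widetilde\Ni=T^*G/B$.
This fibre is the reduced preimage of $\Ni$, and $\widetilde\Ni\to\Ni$ is semismall.

\begin{lemma}\label{springer}
We have $H^q(\widetilde\Ni,\Omega^p)=0$ for $q>p$.
Further, the restriction map $H^p(\widetilde\fg,\Omega^p)\to H^p(\widetilde\Ni,\Omega^p)$ is surjective.
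\end{lemma}
\begin{proof}
The first claim is a case of Kaledin's vanishing \cite{Kal}; we recall the argument.
Let $2d=\dim\Ni$.
By semismallness, $\mu_*\Q_{\widetilde\Ni}[2d]$ is a Hodge module.
Since $\Ni$ is affine, Section \ref{dubois} gives $H^q(\widetilde\Ni,\Omega^p)=0$ for $p+q>2d$.
The symplectic form identifies $\Omega^p$ with $\Omega^{2d-p}$, and the claim follows.

Next, we have
\[
R\Gamma(\widetilde\fg,\Omega^p_{\widetilde\fg/\fh})\otimes^L_{\OO(\fh)}\C=R\Gamma(\widetilde\Ni,\Omega^p).
\]
The modules $H^q(\widetilde\fg,\Omega^p_{\widetilde\fg/\fh})$ are graded by dilation, and are finitely generated over $\OO(\fg)$.
By Nakayama's lemma, they vanish for $q>p$. Consequently, $H^p(\widetilde\fg,\Omega^p_{\widetilde\fg/\fh})$ maps onto $H^p(\widetilde\Ni,\Omega^p)$.
The kernel of $\Omega^p_{\widetilde\fg}\to\Omega^p_{\widetilde\fg/\fh}$ is filtered by the bundles $\bigwedge^a\fh^*\otimes\Omega^{p-a}_{\widetilde\fg/\fh}$, for $a\geq1$.
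These have no $H^{p+1}$, which proves the second claim.
\end{proof}

\begin{prop}\label{nilcone}
The nilpotent cone has property (V).
\end{prop}
\begin{proof}
Since $\fg$ is smooth, the decomposition theorem gives a retraction $r$ of the natural map $\Q_\fg\to\mu_*\Q_{\widetilde\fg}$.
By proper base change, $r$ restricts to a retraction of $\Q_\Ni\to\mu_*\Q_{\widetilde\Ni}$.
Applying $\gr^p_F\DR$, we get a commutative square
\[
\begin{array}{ccc}
H^q(\widetilde\fg,\Omega^p)&\longrightarrow&H^q(\widetilde\Ni,\Omega^p)\\[2pt]
\big\downarrow&&\big\downarrow\\[2pt]
H^q(\fg,\Omega^p)&\longrightarrow&\mathbb H^q(\Ni,\DB^p_\Ni)
\end{array}
\]
with surjective vertical maps.
For $q\geq p$, the top map is surjective by Lemma \ref{springer}, and hence so is the bottom map.
For $q\geq1$, the source of the bottom map is zero.
Since $\Ni$ is affine, this proves (V).
\end{proof}

\begin{theorem}\label{typeA}
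For $G=SL_n$, every Schubert variety in $LG/\mathcal P$ has property (V).
\end{theorem}
\begin{proof}
We may assume $\mathcal P=\mathcal B$.
Let $X_m$ be the variety of lattices $\Lambda\subset t^{-m}\C[[t]]^n$ of colength $N=mn$.
The $X_m$ are closed $\mathcal B$-stable subvarieties that exhaust the affine Grassmannian of $SL_n$.

Consider the principal $GL_N$-bundle over $X_m$ of bases of the quotient by $\Lambda$.
A point of this bundle is a nilpotent $N\times N$ matrix, giving the action of $t$, together with $n$ vectors that generate $\C^N$ under it.
The bundle is therefore an open subset of $\Ni\times(\C^N)^n$, where $\Ni$ is the nilpotent cone of $\mathfrak{sl}_N$.
By Proposition \ref{nilcone}, the variety $X_m$ has property (V), and hence so does its preimage in $\Fl$.
Every Schubert variety in $\Fl$ lies in such a preimage, and we apply Corollary \ref{onto}.
\end{proof}

This completes the proof of Theorem \ref{introDB}.

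\section{Stably Trivial Bundles on Cones}

Fix a cone $X$, and embed it in $\A^N$ by homogeneous generators of positive degree.
The grading gives a map $h:\A^N\times\A^1\to\A^N$, with $h(x,1)=x$ and $h(x,0)=0$, which takes $X\times\A^1$ into $X$.
In this section, we prove Proposition \ref{free} by doing obstruction theory on smooth neighbourhoods of $X$.

\subsection{Neighbourhoods}
A \emph{neighbourhood} of $X$ is a connected affine variety $S$, \'etale over $\A^N$, together with a lift of $X\subset\A^N$ to $S$.
To \emph{shrink} $S$ is to replace it by a neighbourhood mapping to it.
The limit of all neighbourhoods is the henselization $X^h$ of $\A^N$ along $X$.
For a Nisnevich sheaf $M$ on smooth varieties, we set
\[
H^j(X^h,M)=\varinjlim H^j_{\mathrm{Nis}}(S,M).
\]

\subsection{Motivic Homotopy Theory}\label{motivic}
We write $[\ ,\ ]$ for maps in the $\A^1$-homotopy category over $\C$.
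A \emph{homotopy module} $M=(M_a)_{a\in\Z}$ is an object in the heart of the homotopy $t$-structure on motivic spectra.
It is a graded sheaf of modules over the Milnor--Witt $K$-theory $\KMW_*$, and its spectrum represents the groups $H^j(-,M_a)$.
Let $\Sigma=\A^n\setminus0$, with $n\geq3$, and let $\pi_i$ be its $\A^1$-homotopy sheaves.
We use the following results.
\begin{enumerate}
\item For $S$ smooth and affine, $[S,BGL_r]$ is the set of isomorphism classes of rank $r$ vector bundles on $S$, see \cite{Mor,AHW}.
\item We have $\pi_i=0$ for $i\leq n-2$.
The Postnikov tower $\Sigma^{(i)}\to\Sigma^{(i-1)}$ consists of principal fibrations with fibres $K(\pi_i,i)$, and $[S,\Sigma]=[S,\Sigma^{(i)}]$ for $i\geq\dim S$, see \cite{Mor}.
\item Each $\pi_i$ is the degree zero part of a homotopy module.
Indeed, the homotopy sheaves of the sphere $\Sigma\simeq S^{2n-1,n}$ are very $n$-effective \cite[\S4]{ABH}, and such sheaves extend to homotopy modules when $n\geq3$, see \cite{BY,Bac}.
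\item The map $\varphi_m(x)=(x_1^m,x_2,\ldots,x_n)$ induces automorphisms of the sheaves $\pi_i\otimes\Z[1/m]$.
Indeed, $\varphi_m$ has degree $m$ over $\C$, so it is a $\Z[1/m]$-equivalence, and localization of simply connected spaces localizes their homotopy sheaves, see \cite{AFH}.
\end{enumerate}

The next two lemmas adapt Suslin's rigidity argument (cf. \cite{SV,AD,Dru}) to the henselization along the singular variety $X$.

\begin{lemma}\label{curve}
Let $S$ be a neighbourhood, and $m\geq1$.
There exist a neighbourhood $T\to S$, a normal variety $\overline C$ projective over $T$, an open subset $C\subset\overline C$ \'etale over $T\times\A^1$, a map $f:C\to S$, and sections $\sigma_0,\sigma_1:T\to C$ with disjoint images $T_0,T_1$, such that:
\begin{enumerate}
\item The map $f\sigma_0$ is constant, and $f\sigma_1$ is the map $T\to S$.
\item There is a rational function $g$ on $\overline C$, regular near $Z=\overline C\setminus C$, such that $g|_Z=1$ and $\operatorname{div}g\equiv T_1-T_0$ modulo $m$.
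\end{enumerate}
\end{lemma}
\begin{proof}
Start with $T=S$, and pull back $S\to\A^N$ along $h:T\times\A^1\to\A^N$.
The result is \'etale over $T\times\A^1$.
It has compatible sections over $X\times\A^1$, $T\times0$, and $T\times1$, given by $h$, by the vertex of $X$, and by the identity of $S$ respectively.
Let $C'$ be the component containing these sections, and $f$ its projection to $S$. Then (1) holds.

Let $P$ be the normalization of $T\times\PP^1$ in the function field of $C'$.
It contains $C'$ as an open subset, and $T_0$ as a Cartier divisor.
Since $T_0$ is affine, the maps
\[
H^1(P,\OO((a-1)T_0))\longrightarrow H^1(P,\OO(aT_0))
\]
are surjections of Noetherian $\OO(T)$-modules, hence isomorphisms for large $a$.
For such $a$, sections of $\OO(aT_0)|_{T_0}$ extend to $P$, so $\OO(aT_0)$ is globally generated.

Let $P\to\overline C$ be the resulting contraction with connected fibres.
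Its exceptional locus $E$ is the union of those components of fibres of $P\to T$ which miss $T_0$.
Since $C'$ is smooth over $T$, the set $E$ misses both $T_0$ and $X\times\A^1$.
After shrinking $T$, it also misses $T_1$.
Set $C=C'\setminus E$. This is open in $\overline C$, and $T_0$ is ample on $\overline C$.

Let $\operatorname{Pic}(\overline C,Z)$ be the group of line bundles on $\overline C$ trivialized along $Z$, and let $p:C\to T$ be the projection.
The Kummer sequence embeds $\operatorname{Pic}(\overline C,Z)/m$ in $H^2_{\text{\rm\'et}}(T,Rp_!\mu_m)$, see \cite{SV}.
By Gabber's affine base change theorem \cite{Gab} and proper base change, the direct limit of the latter groups, as $T$ shrinks, is $H^2_{\text{\rm\'et}}(X,Rp_!\mu_m)$.
Over $X$, the class of $T_1-T_0$ comes from the open subset $X\times\A^1$ of $C|_X$.
There it vanishes, being the divisor of the function $(t-1)/t$, which equals $1$ at infinity.

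So, after shrinking $T$, the class of $T_1-T_0$ is the $m$-th power of some pair $(\mathcal L,\tau)\in\operatorname{Pic}(\overline C,Z)$.
For large $a$, the trivialization $\tau$ extends to a section of $\mathcal L(aT_0)$, whose divisor $\Delta$ misses $Z$.
Then $T_1-T_0-m(\Delta-aT_0)$ is trivial in $\operatorname{Pic}(\overline C,Z)$. This proves (2).
\end{proof}

\begin{lemma}\label{rigid}
Let $M$ be a homotopy module with $mM=0$, for some $m\geq1$. Then $H^j(X^h,M_0)=0$ for $j\geq1$.
\end{lemma}
\begin{proof}
Take a class in $H^j(S,M_0)$, and apply Lemma \ref{curve}. Let $\xi$ be its pull-back to $C$.
We have $\sigma_0^*\xi=0$, and must show that $\sigma_1^*\xi=0$.
Let $F\subset C$ be the union of $T_0$, $T_1$, and the support of $\operatorname{div}g$. It is closed in $\overline C$.
The unit $g$ gives a section $[g]$ of $\KMW_1$ on $C\setminus F$, with boundary $\partial[g]\in H^1_F(C,\KMW_1)$.

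We first prove a reciprocity law, using the six operations on motivic spectra \cite{CD}.
For $q:W\to T$, let $B(W)$ be the graded group of maps $\mathbf 1_W\to q^!M[*]$.
It is covariant for proper maps, and has localization sequences.
The tangent bundle of $C$ over $T$ is trivial. So, up to a shift of degree, purity gives
\[
B(C\setminus F)=H^*(C\setminus F,M_1),\qquad B(F)=H^*_F(C,M_1).
\]
Push-forward from $F$ to $T$ is then a map $\operatorname{tr}:H^{j+1}_F(C,M_1)\to H^j(T,M_0)$.

Let $\iota:C\setminus F\to\overline C\setminus F$ be the inclusion.
Since $g|_Z=1$, the map $\mathbf 1\to\Sigma^\infty\mathbb G_m$ defined by $g$ on $\overline C\setminus F$ factors through $\iota_!\Sigma^\infty\mathbb G_m$.
By purity and adjunction, $\xi$ defines a map from $\iota_!\Sigma^\infty\mathbb G_m$ to a shift of $q^!M$.
The composite is a class in $B(\overline C\setminus F)$ extending $[g]\xi$.
By excision, its boundary in $B(F)$ is $\pm\partial[g]\cdot\xi$.
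This boundary vanishes in $B(\overline C)$, and hence in $B(T)$. Thus
\begin{align}\label{weil}
\operatorname{tr}(\partial[g]\cdot\xi)=0.
\end{align}

Since $mM=0$, we may replace $\partial[g]$ by its image in $H^1_F(C,\KMW_1/m)$.
By the Rost--Schmid complex \cite[Chapter 5]{Mor}, this image is determined by its components at the generic points of $F$.
At such a point, write $g=u\varpi^a$, with $u$ a unit and $\varpi$ a uniformizer.
As $-1$ is a square, the residue of $[g]$ is $a\langle u\rangle$, in the Grothendieck--Witt ring of the residue field.
Hence $\partial[g]=\gamma_0+\gamma_1$ modulo $m$, with $\gamma_i$ supported on $T_i$.

Under the Thom isomorphism for $T_i\subset C$, the class $\gamma_i$ corresponds to a section $u_i$ of $\KMW_0/m$ on $T$, and $\gamma_i\xi$ corresponds to $u_i\sigma_i^*\xi$.
In particular, $\gamma_0\xi=0$.
The map $\operatorname{tr}$ is an isomorphism on $B(T_1)$, so \eqref{weil} gives $u_1\sigma_1^*\xi=0$.
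Finally, $u_1^2=\langle u\rangle^2=1$ at the generic point of $T$, and hence everywhere. Thus $\sigma_1^*\xi=0$.
\end{proof}

\begin{prop}\label{free}
Every stably trivial vector bundle on a cone is trivial.
\end{prop}
\begin{proof}
By induction, it suffices to treat a bundle $P$ of rank $r$ with $P\oplus\OO$ trivial.
For $r=1$, take determinants.
Suppose $r\geq2$, and set $n=r+1$ and $m=r!$.
Then $P$ is the kernel of a unimodular row of length $n$.
The row extends to a map $v:S\to\Sigma$ on some neighbourhood $S$.

By Section \ref{motivic}(3), Lemma \ref{rigid} applies to the kernel and cokernel of multiplication by $m$ on $\pi_i$.
Hence $m$ acts bijectively on $H^j(X^h,\pi_i)$ for $j\geq2$.
By Section \ref{motivic}(4), so does $\varphi=\varphi_m$.

We claim that, after shrinking $S$, we have $v=\varphi u$ for some $u\in[S,\Sigma]$.
Let $v_i$ be the image of $v$ in $[S,\Sigma^{(i)}]$.
The space $\Sigma^{(n-2)}$ is a point.
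Suppose $i\geq n-1\geq2$, and that we have found $u_{i-1}$ with $\varphi u_{i-1}=v_{i-1}$.
The obstruction to lifting $u_{i-1}$ lies in $H^{i+1}(S,\pi_i)$.
Its image under $\varphi$ is the obstruction for $v_{i-1}$, which is zero.
So after shrinking $S$, there is a lift $u_i'$.
Now $v_i$ and $\varphi u_i'$ differ by the action of a class in $H^i(S,\pi_i)$.
After shrinking again, this class has the form $\varphi(c)$, and we let $u_i$ be the translate of $u_i'$ by $c$.
All neighbourhoods have dimension $N$, so finitely many steps prove the claim.

Let $\kappa\in[\Sigma,BGL_r]$ classify the kernel of the universal row.
The smooth affine quadric $Q=\{\sum x_iy_i=1\}$ maps to $\Sigma$ by an $\A^1$-equivalence.
By Suslin's theorem \cite{Sus}, the row $(x_1^{r!},x_2,\ldots,x_n)$ on $Q$ has free kernel.
Hence $\kappa\varphi$ is trivial, and so is $\kappa v=\kappa\varphi u$.
By Section \ref{motivic}(1), the kernel of $v$ is trivial on $S$. Its restriction to $X$ is $P$.
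\end{proof}

\section{Orbit Closures and Conormal Varieties}

In this section, we prove Theorem \ref{introMain}.
Lemma \ref{k0} and Proposition \ref{free} give the following criterion.

\begin{theorem}\label{criterion}
Every vector bundle on a normal cone with property (V) is trivial.
\end{theorem}

It remains to check the hypotheses in each of the four cases.

\subsection{Nilpotent Orbit Closures}
The orbit closure of a nilpotent representation of a cyclic quiver is stable under dilation, since there are only finitely many nilpotent orbits. Hence it is a cone.
By \cite{Lus81} and \cite[\S11]{Lus90}, it is an open subset of a Schubert variety of affine type $A$.
It is therefore normal, and has property (V) by Theorem \ref{typeA}.
This proves Theorem \ref{introMain}(1).

The nilpotent cone of a semisimple Lie algebra is normal by Kostant's theorem \cite{Kos}, and has property (V) by Proposition \ref{nilcone}.
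This proves Theorem \ref{introMain}(2).

\subsection{Slices of Schubert Varieties}
By Section \ref{schubert}, a Kazhdan--Lusztig slice of $X(w)$ is a normal cone, and it has property (V) whenever $X(w)$ does.
In affine type $A$, we apply Theorem \ref{typeA}.
In finite type, the flag variety is itself a smooth Schubert variety containing $X(w)$, and we apply Theorem \ref{introDB}(3).
This proves Theorem \ref{introMain}(3).

\subsection{Conormal Varieties}
Let $G/P$ be a cominuscule Grassmannian, and $w_0$ the longest element in the Weyl group of $G$.
We recall the main results of \cite{LSi}.
There is an open embedding $\phi$ of $T^*G/P$ into a Schubert variety $X(\tau)$ of the loop group $LG$.
Further, if $X(w_0w)\subset G/P$ is smooth, then $\phi$ identifies the conormal variety $N^*X(w)$ with an open subset of a Schubert subvariety of $X(\tau)$.

\begin{prop}\label{conormal}
If $X(w_0w)$ is smooth, then $N^*X(w)$ is normal and has property (V).
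\end{prop}
\begin{proof}
Normality is inherited from the Schubert variety.
The variety $X(\tau)$ is smooth along its open subset $\phi(T^*G/P)$, which contains $\phi(N^*X(w))$.
Now apply parts (1) and (3) of Theorem \ref{introDB}.
\end{proof}

A usual, symmetric, or skew-symmetric determinantal variety is the opposite cell of a Schubert variety $X(w)$ in a cominuscule Grassmannian \cite{LSe}. For these $w$, the variety $X(w_0w)$ is smooth, see \cite[\S5]{LSi}.
The conormal variety of the determinantal variety is thus an open subset of a variety as in Proposition \ref{conormal}.
It is also closed and stable under dilation in a vector space of pairs of matrices, and hence is a cone.
Theorem \ref{criterion} now gives Theorem \ref{introMain}(4).

\begin{thebibliography}{CHWW2}

\bibitem[AD]{AD} A. Ananyevskiy and A. Druzhinin, \emph{Rigidity for linear framed presheaves and generalized motivic cohomology theories}, Adv. Math. 333 (2018).

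\bibitem[ABH]{ABH} A. Asok, T. Bachmann, and M. J. Hopkins, \emph{On $\PP^1$-stabilization in unstable motivic homotopy theory}, Ann. of Math., to appear; arXiv:2306.04631.

\bibitem[AFH]{AFH} A. Asok, J. Fasel, and M. J. Hopkins, \emph{Localization and nilpotent spaces in $\A^1$-homotopy theory}, Compos. Math. 158 (2022).

\bibitem[AHW]{AHW} A. Asok, M. Hoyois, and M. Wendt, \emph{Affine representability results in $\A^1$-homotopy theory I: vector bundles}, Duke Math. J. 166 (2017).

\bibitem[Bac]{Bac} T. Bachmann, \emph{The zeroth $\PP^1$-stable homotopy sheaf of a motivic space}, J. Inst. Math. Jussieu 22 (2023).

\bibitem[BY]{BY} T. Bachmann and M. Yakerson, \emph{Towards conservativity of $\mathbb G_m$-stabilization}, Geom. Topol. 24 (2020).

\bibitem[Ban]{Ban} S. Banerjee, \emph{Stability theorems for positively graded domains and a question of Lindel}, arXiv:2306.12778.

\bibitem[BR]{BR} R. Bezrukavnikov and S. Riche, \emph{Affine braid group actions on derived categories of Springer resolutions}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).

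\bibitem[Bri]{Bri} M. Brion, \emph{Vanishing theorems for Dolbeault cohomology of log homogeneous varieties}, Tohoku Math. J. 61 (2009).

\bibitem[Bro]{Bro} A. Broer, \emph{A vanishing theorem for Dolbeault cohomology of homogeneous vector bundles}, J. Reine Angew. Math. 493 (1997).

\bibitem[CD]{CD} D.-C. Cisinski and F. D\'eglise, \emph{Triangulated categories of mixed motives}, Springer, 2019.

\bibitem[CHWW1]{CHWW1} G. Corti\~nas, C. Haesemeyer, M. Walker, and C. Weibel, \emph{Bass' $NK$ groups and cdh-fibrant Hochschild homology}, Invent. Math. 181 (2010).

\bibitem[CHWW2]{CHWW2} G. Corti\~nas, C. Haesemeyer, M. Walker, and C. Weibel, \emph{$K$-theory of cones of smooth varieties}, J. Algebraic Geom. 22 (2013).

\bibitem[Dru]{Dru} A. Druzhinin, \emph{Rigidity for smooth affine pairs over a field}, arXiv:1809.04158.

\bibitem[FRS]{FRS} J. Fasel, R. A. Rao, and R. G. Swan, \emph{On stably free modules over affine algebras}, Publ. Math. IH\'ES 116 (2012).

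\bibitem[FGT]{FGT} S. Fishel, I. Grojnowski, and C. Teleman, \emph{The strong Macdonald conjecture and Hodge theory on the loop Grassmannian}, Ann. of Math. 168 (2008).

\bibitem[Gab]{Gab} O. Gabber, \emph{Affine analog of the proper base change theorem}, Israel J. Math. 87 (1994).

\bibitem[Gin]{Gin} V. Ginzburg, \emph{Isospectral commuting variety, the Harish-Chandra $\mathcal D$-module, and principal nilpotent pairs}, Duke Math. J. 161 (2012).

\bibitem[Gub]{Gub} J. Gubeladze, \emph{Anderson's conjecture and the maximal monoid class over which projective modules are free}, Mat. Sb. 135 (1988).

\bibitem[HJ]{HJ} A. Huber and C. J\"order, \emph{Differential forms in the h-topology}, Algebr. Geom. 1 (2014).

\bibitem[Kal]{Kal} D. Kaledin, \emph{Symplectic singularities from the Poisson point of view}, J. Reine Angew. Math. 600 (2006).

\bibitem[KL]{KL} D. Kazhdan and G. Lusztig, \emph{Schubert varieties and Poincar\'e duality}, Proc. Sympos. Pure Math. 36, Amer. Math. Soc., 1980.

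\bibitem[Kos]{Kos} B. Kostant, \emph{Lie group representations on polynomial rings}, Amer. J. Math. 85 (1963).

\bibitem[Kum]{Kum} S. Kumar, \emph{Kac--Moody groups, their flag varieties and representation theory}, Birkh\"auser, 2002.

\bibitem[LSe]{LSe} V. Lakshmibai and C. S. Seshadri, \emph{Geometry of $G/P$ II}, Proc. Indian Acad. Sci. Sect. A 87 (1978).

\bibitem[LSi]{LSi} V. Lakshmibai and R. Singh, \emph{Conormal varieties on the cominuscule Grassmannian}, arXiv:1712.06737.

\bibitem[Lam]{Lam} T. Y. Lam, \emph{Serre's problem on projective modules}, Springer, 2006.

\bibitem[Lus81]{Lus81} G. Lusztig, \emph{Green polynomials and singularities of unipotent classes}, Adv. Math. 42 (1981).

\bibitem[Lus90]{Lus90} G. Lusztig, \emph{Canonical bases arising from quantized enveloping algebras}, J. Amer. Math. Soc. 3 (1990).

\bibitem[Mor]{Mor} F. Morel, \emph{$\A^1$-algebraic topology over a field}, Lecture Notes in Math. 2052, Springer, 2012.

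\bibitem[Rao]{Rao} R. A. Rao, \emph{The Bass--Quillen conjecture in dimension three but characteristic $\neq2,3$ via a question of Suslin}, Invent. Math. 93 (1988).

\bibitem[Sai90]{Sai90} M. Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. 26 (1990).

\bibitem[Sai00]{Sai00} M. Saito, \emph{Mixed Hodge complexes on algebraic varieties}, Math. Ann. 316 (2000).

\bibitem[Str]{Str} E. Strickland, \emph{On the conormal bundle of the determinantal variety}, J. Algebra 75 (1982).

\bibitem[Sus]{Sus} A. Suslin, \emph{On stably free modules}, Mat. Sb. 102 (1977).

\bibitem[SV]{SV} A. Suslin and V. Voevodsky, \emph{Singular homology of abstract algebraic varieties}, Invent. Math. 123 (1996).

\end{thebibliography}

\end{document}
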